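\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\T{\mathbb T}
\def\HH{\mathcal H}
\def\eps{\varepsilon}
\def\Hom{{\rm Hom}}
\def\action{\curvearrowright}

\begin{document}

\title[Orbit stacks and rotation sets]{Orbit stacks and the rotation sets of minimal torus homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the rotation sets of the minimal homeomorphisms of the two-torus that are homotopic to the identity. They are exactly the points and compact segments lying on a line of irrational slope without rational points. In particular, the Franks--Misiurewicz conjecture fails for almost every segment in the plane. For the necessity of this condition we work with the orbit stack of the homeomorphism, whose fundamental group $\Z^3$ puts time and deck transformations on the same footing. As applications, we show that almost every segment is the rotation set of a bi-H\"older minimal homeomorphism, that a generic segment is the rotation set of a homeomorphism but of no diffeomorphism, and that a quasi-periodic scalar differential equation need not have a rotation number.
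\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f$ be a homeomorphism of the torus $\T^2=\R^2/\Z^2$ homotopic to the identity, and let $F$ be a lift to the plane. The {\em rotation set} $\rho(F)\subset\R^2$ collects the limits of the average displacements $(F^n(z)-z)/n$ along longer and longer pieces of orbits. It was introduced by Misiurewicz and Ziemian \cite{mz}, who proved that it is compact and convex, and a basic problem ever since has been to decide which convex sets occur. Here we consider this problem for the {\em minimal} homeomorphisms, those with every orbit dense. On the circle their rotation numbers are the irrational numbers. On the torus their rotation sets have empty interior, so the question is about points and segments.

The first examples of rotation segments come from flows. Franks and Misiurewicz \cite{fm} classified the rotation sets of toral flows, and were led in 1990 to the following conjecture for arbitrary homeomorphisms:

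\smallskip

{\em If a nondegenerate segment is a rotation set, then either it has rational slope and contains a rational point, or it has irrational slope and a rational endpoint.}

\smallskip

The conjecture excludes three kinds of segments. Those of irrational slope with a rational point in their interior were ruled out by Le Calvez and Tal \cite{lt}. Those of rational slope without rational points were ruled out for minimal homeomorphisms by Koropecki, Passeggi and Sambarino \cite{kps}, building on work of Kocsard \cite{ko} and of J\"ager and Tal \cite{jt}; see also \cite{ps}. For the third kind, irrational slope and no rational points, Avila announced in 2014 a smooth minimal counterexample. It is reported in \cite{bcj,kps,lt} and, as far as we know, remains unpublished. Almost every segment is of this third kind, and the announcement leaves open which of them are rotation sets.

Our purpose is to give the complete answer for minimal homeomorphisms. Call a line {\em totally irrational} if it has irrational slope and contains no rational point. The main result is the Realization Theorem \ref{thm1}: every compact segment of a totally irrational line is the rotation set of a minimal homeomorphism. There is no Liouville or Diophantine condition on the line, and no condition on the endpoints. Together with the known obstructions, it yields the Classification Theorem \ref{thm2}:

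\smallskip

{\em A subset of the plane is the rotation set of a minimal torus homeomorphism if and only if it is a nonempty compact convex subset of a totally irrational line.}

\smallskip

For the necessity we use an idea of Cabrera, del Hoyo and Pujals \cite{chp}. They show that the {\em orbit stack} of a dynamics amounts to the action on the universal cover of the group of all lifts of its iterates, and that the dynamics is recovered from the stack by singling out one cohomology class. For the torus this group is $\Z^3$, and the distinguished class counts the iterations. Some of the {\em other} integral classes present the same stack by a different homeomorphism, and this carries obstructions from one segment to another. For diffeomorphisms this goes back to Kwapisz \cite{kw}, and its consequence for minimal maps is noted in \cite{kps}, so the necessity half of the classification is essentially known.

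The realization is a direct construction on the suspension. A line of the plane determines a plane in $\R^3$, and the line is totally irrational exactly when the integral classes restrict to a dense set of linear forms on that plane. There are then circle-valued functions on the suspension $\T^3$ that vary as slowly as we please along the plane, in almost any prescribed direction. We enclose the vector field we are looking for between a slow one and a fast one, and we use these functions to bring the two uniformly close, while their mean speeds stay apart and their Lipschitz constants along the direction of the line stay bounded. In the limit there is a single flow with both mean speeds. The approximating flows are conjugate to linear ones, as in the method of Anosov and Katok \cite{ak}, but convergence comes from monotonicity, as in the method of sub- and supersolutions. The construction is elementary and does not use Avila's example.

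The homeomorphisms we obtain are not claimed to be smooth, and in general they cannot be. We prove that they can be taken bi-H\"older for Lebesgue almost every segment, and that a Baire generic segment is not the rotation set of any bi-H\"older homeomorphism. Thus homeomorphisms have strictly more rotation sets than diffeomorphisms.

\smallskip

\noindent{\bf Organization.}
Section 2 states the results on rotation sets that we quote. In section 3 we read the rotation set off the orbit stack. Section 4 introduces potentials and pencils on the suspension, and section 5 proves the key lemma, which narrows a pencil. The two main theorems are in section 6. Section 7 contains the applications to regularity and to differential equations.

\section{Background on rotation sets}

This section fixes the notation and lists the known theorems we need. None of them is used in the proof of the Realization Theorem.

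\medskip

Let $\HH$ be the set of homeomorphisms of $\R^2$ that commute with the integer translations, with the topology of uniform convergence. These are the lifts of the torus homeomorphisms homotopic to the identity. We write $f$ for the map of $\T^2$ induced by $F\in\HH$. The {\bf rotation set} of $F$ is
$$\rho(F)=\Big\{\lim_{i\to\infty}\frac{F^{n_i}(z_i)-z_i}{n_i}\ :\ z_i\in\R^2,\ n_i\to+\infty\Big\}.$$
A point is {\bf rational} if it belongs to $\Q^2$, and vertical lines count as having rational slope. The following statements hold for every $F\in\HH$.

\begin{enumerate}[(R1)]
\item The set $\rho(F)$ is nonempty, compact and convex, and each of its extreme points equals $\lim_n(F^n(z)-z)/n$ for some $z$ \cite{mz}.
\item If $F_j\to F$ in $\HH$, then every limit of points $w_j\in\rho(F_j)$ belongs to $\rho(F)$ \cite{mz}. If moreover $\rho(F)$ has nonempty interior, then $\rho(F_j)\to\rho(F)$ in the Hausdorff metric \cite{mz2}.
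\item If $\rho(F)$ has a rational extreme point \cite{f1}, or nonempty interior \cite{f2}, then $f$ has a periodic point.
\item The set $\rho(F)$ is not a segment of irrational slope with a rational point in its relative interior \cite[Thm. C]{lt}.
\item If $f$ is minimal and $\rho(F)$ is a nondegenerate segment, then this segment has irrational slope and contains no rational point \cite[Thm. II]{kps}.
\end{enumerate}

Given an affine line $\ell\subset\R^2$, let $P_\ell\subset\R\times\R^2$ be the plane spanned by $\{1\}\times\ell$. A nonzero vector $(n,v)\in P_\ell\cap\Z^3$ gives a rational point $v/n$ of $\ell$ if $n\neq0$, and a rational direction of $\ell$ if $n=0$. So $\ell$ is {\bf totally irrational} if and only if $P_\ell\cap\Z^3=0$.

\begin{example}\label{ex:lines}
The line $\{z:\omega\cdot z=1\}$ is totally irrational if and only if $1,\omega_1,\omega_2$ are linearly independent over $\Q$. Every point outside $\Q^2$ lies on a totally irrational line, because only countably many lines through it have rational slope or meet $\Q^2$.
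\end{example}

\begin{example}\label{ex:typical}
We parametrize segments $[a,b]$ by the pairs $(a,b)\in\R^4$, and the words {\bf almost every} and {\bf generic} refer to Lebesgue measure and Baire category in $\R^4$. For each nonzero $e\in\Z^3$, the equation $\det((1,a),(1,b),e)=0$ defines a proper algebraic subset. Hence almost every segment, and also a generic segment, spans a totally irrational line.
\end{example}

\section{The rotation cone of an orbit stack}

We now check that the cone over the rotation set depends only on the orbit stack, and we use it to produce other homeomorphisms with the same stack.

\medskip

Following \cite[\S4]{chp}, we attach to $F\in\HH$ its {\bf lifted action}
$$\Z^3\action\R^2,\qquad (n,v)\cdot z=F^n(z)-v,\qquad (n,v)\in\Z\times\Z^2.$$
The map $f$ is minimal if and only if all the orbits of this action are dense. In the smooth category, two orbit stacks are isomorphic exactly when the lifted actions are conjugate up to an isomorphism of the groups \cite[\S6]{chp}. For homeomorphisms we adopt this as the meaning of an {\bf isomorphism of orbit stacks} $\T^2//f\simeq\T^2//f'$, and no more stack theory is required. The group $\Z^3$ is the fundamental group of the stack. We call the elements of $\Hom(\Z^3,\Z)$ {\bf integral classes}, and regard them as linear forms on $\R^3$. The class $(n,v)\mapsto n$ is the characteristic class of $f$ in the sense of \cite[\S8]{chp}.

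The {\bf rotation cone} of $F$ is the closed double cone
$$C(F)=\{t(1,w):t\in\R,\ w\in\rho(F)\}\subset\R^3.$$
It can be described without reference to the characteristic class. For a compact set $B\subset\R^2$, put $S(B)=\{g\in\Z^3:(g\cdot B)\cap B\neq\emptyset\}$.

\begin{lemma}\label{lemma:cone}
If $B\supset[0,1]^2$, then the accumulation points of $g/|g|$, as $g\to\infty$ in $S(B)$, are the unit vectors of $C(F)$.
\end{lemma}

\begin{proof}
Both $S(B)$ and $C(F)$ are symmetric about the origin. If $(n,v)\in S(B)$, then $|F^n(z)-z-v|\le{\rm diam}\,B$ for some $z$. Since $F-{\rm id}$ is bounded, $|n|\to\infty$ as $(n,v)\to\infty$ in $S(B)$. By symmetry we may assume that $n\to+\infty$, and then $v/n$ accumulates only on $\rho(F)$. Conversely, write $w\in\rho(F)$ as the limit of $(F^{n_i}(z_i)-z_i)/n_i$ with $z_i\in[0,1]^2$, and pick $v_i\in\Z^2$ with $F^{n_i}(z_i)-v_i\in[0,1]^2$. Then $(n_i,v_i)\in S(B)$ and $v_i/n_i\to w$.
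\end{proof}

The next statement is a two-dimensional counterpart of the action of $GL_2(\Z)$ on rotation numbers in \cite[\S9]{chp}. For diffeomorphisms it is due to Kwapisz \cite{kw}, in the language of flow equivalence. We give a direct proof for homeomorphisms, and use no result of that paper.

\begin{proposition}\label{prop:change}
Let $F\in\HH$, and let $A\in GL_3(\Z)$ be a matrix whose first row does not vanish at any point of $\{1\}\times\rho(F)$. Then there is $F'\in\HH$ with $\T^2//f'\simeq\T^2//f$ and $C(F')=A\,C(F)$. If $f$ is minimal then so is $f'$.
\end{proposition}

\begin{proof}
The plane spanned by $K=A^{-1}(0\times\Z^2)$ meets $C(F)$ only at the origin. By Lemma \ref{lemma:cone}, the set $K\cap S(B)$ is finite for every compact $B$. So $K$ acts properly on $\R^2$, and also freely, being torsion free. The action preserves the orientation. Hence $\R^2/K$ is an orientable surface with fundamental group $\Z^2$, that is, a torus. Every automorphism of $\Z^2$ is induced by a linear homeomorphism of $\T^2$, so we can choose a homeomorphism $\R^2/K\to\T^2$ with a lift $H:\R^2\to\R^2$ satisfying $H(g\cdot z)=H(z)-v$ whenever $Ag=(0,v)$.

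Let $g_0=A^{-1}(1,0,0)$ and define $F'(z)=H(g_0\cdot H^{-1}(z))$. Then $F'\in\HH$, and $H(g\cdot z)=(Ag)\cdot H(z)$ for all $g\in\Z^3$, where the action on the right is the lifted action of $F'$. This is an isomorphism of orbit stacks, and it preserves the density of orbits. Lemma \ref{lemma:cone}, applied to a large ball $B$ and to $H(B)$, gives $C(F')=A\,C(F)$.
\end{proof}

\section{Potentials on the suspension}

To construct homeomorphisms we use suspension flows on $\T^3$, where every integral class is represented by a circle-valued function. In this section we describe the flows we use, and the barriers that control their speed.

\medskip

Throughout sections 4 and 5 we fix a totally irrational line $\ell=a+\R u$ and a number $L\ge0$. The set to be realized is $I=a+[0,L]u$. The vectors
$$Y=(1,a),\qquad V=(0,u)$$
form a basis of $P_\ell$, and we also view them as constant vector fields on $\T^3=\R^3/\Z^3$. Functions on $\T^3$ are identified with periodic functions on $\R^3$. The hypothesis on $\ell$ enters only through the following lemma.

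\begin{lemma}\label{lemma:dense}
The pairs $(k(Y),k(V))$, where $k$ runs over the integral classes, are dense in $\R^2$. Moreover, the linear flow of $Y+cV$ on $\T^3$ is minimal for all but countably many $c\in\R$.
\end{lemma}

\begin{proof}
These pairs form a subgroup of $\R^2$. If it were not dense, then by Kronecker's theorem some nonzero linear form $(r,s)$ would take integer values on it. Then $rY+sV$ would be a nonzero vector of $P_\ell\cap\Z^3$. For the second claim, the flow is minimal unless $k(Y)+ck(V)=0$ for some integral class $k\ne0$. Such a $k$ cannot vanish on $P_\ell$, since its kernel contains nonzero integer vectors. So each $k$ excludes at most one value of $c$.
\end{proof}

By a {\bf curve} we mean a map of the form
$$x(\tau)=x_0+\tau Y+s(\tau)V\in\R^3,\qquad\tau\ge0,$$
with $s$ of class $C^1$ and $s(0)=0$, or its projection to $\T^3$. A {\bf potential} is a pair $h=(c,\eta)\in\R\times C^\infty(\T^3)$ such that $1+V\eta>0$. We put
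$$p=1+V\eta,\qquad q=c-Y\eta,\qquad \sigma=q/p,$$
and call $c$ the {\bf speed} and $\sigma$ the {\bf slope} of $h$. Along any curve we have
\begin{equation}\label{eq:basic}
\frac{d}{d\tau}\big(s(\tau)-c\tau+\eta(x(\tau))\big)=p(x(\tau))\,\big(s'(\tau)-\sigma(x(\tau))\big).
\end{equation}
The {\bf flow of $h$} is that of the smooth vector field $Y+\sigma V$.

\begin{lemma}\label{lemma:linear}
The map $x\mapsto x+\eta(x)V$ is a diffeomorphism of $\T^3$ that conjugates the flow of $h$ to the linear flow of $Y+cV$.
\end{lemma}

\begin{proof}
The map has Jacobian $p>0$ and commutes with $\Z^3$. On each line of $\R^3$ parallel to $V$ it is increasing and has bounded displacement, so it is bijective. It is a conjugacy by \eqref{eq:basic}.
\end{proof}

Potentials form a convex set. Given two of them, $h_0$ and $h_1$, we write $h_\theta=(1-\theta)h_0+\theta h_1$ for $\theta\in[0,1]$, and we denote the associated data by $c_\theta,\eta_\theta,p_\theta,q_\theta,\sigma_\theta$. The first four are affine in $\theta$. We say that $(h_\theta)$ is a {\bf pencil} if
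\begin{enumerate}[(P1)]
\item $c_0<0$ and $c_1>L$;
\item $\sigma_0\le\sigma_1$ on $\T^3$;
\item $|V\sigma_\theta|<1$ on $\T^3$ for every $\theta\in[0,1]$.
\end{enumerate}
In a pencil, $\sigma_\theta(x)$ is nondecreasing in $\theta$, because $\partial_\theta\sigma_\theta=p_0p_1(\sigma_1-\sigma_0)/p_\theta^2$. A curve is {\bf trapped} by the pencil if $\sigma_0(x(\tau))\le s'(\tau)\le\sigma_1(x(\tau))$ for all $\tau$. In that case \eqref{eq:basic}, applied to $h_0$ and $h_1$, gives
\begin{equation}\label{eq:trapped}
c_0\tau-2\|\eta_0\|_\infty\le s(\tau)\le c_1\tau+2\|\eta_1\|_\infty.
\end{equation}

\begin{example}\label{ex:constant}
The potentials $h_0=(-1,0)$ and $h_1=(L+1,0)$ span a pencil, whose slopes are the constants $\sigma_\theta=c_\theta$.
\end{example}

\section{Narrowing a pencil}

We prove here the key lemma: the two extreme slopes of a pencil can be brought arbitrarily close, while their speeds remain on opposite sides of $[0,L]$. The new slopes are obtained by letting the parameter $\theta$ depend on the point through a circle-valued function.

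\medskip

Let $(h_\theta)$ be a pencil. Suppose that $\delta>0$, $\mu\in(0,1)$ and an integral class $k$ satisfy
\begin{equation}\label{eq:class}
k(V)=\delta,\qquad k(Y)=-\delta c_\mu.
\end{equation}
The function $\zeta=k+\delta\eta_\mu$ on $\R^3$ descends to a map $\T^3\to\R/\Z$, and
\begin{equation}\label{eq:zeta}
V\zeta=\delta p_\mu,\qquad Y\zeta=-\delta q_\mu.
\end{equation}
A {\bf profile} is a smooth function $G:\R/\Z\to[0,\infty)$. We write $\bar G$ for its mean, and $\tilde G$ for the primitive of $G-\bar G$ with mean zero. The {\bf modulation} of the pencil by $G$ is the pair $h^G=(c^G,\eta^G)$ given by
\begin{equation}\label{eq:modulation}
c^G=\frac{c_0+\bar Gc_\mu}{1+\bar G},\qquad
\eta^G=\frac{\eta_0+\bar G\eta_\mu+\delta^{-1}\tilde G\circ\zeta}{1+\bar G}.
\end{equation}
We abbreviate $\beta(g)=g/(1+g)$ for $g\ge0$.

\begin{lemma}\label{lemma:modulation}
The pair $h^G$ is a potential. Its speed and slope are
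$$c^G=c_{\mu\beta(\bar G)},\qquad \sigma^G(x)=\sigma_{\theta(x)}(x),\quad\text{where }\ \theta(x)=\mu\,\beta(G(\zeta(x))).$$
Every convex combination of $h^{G_0}$ and $h^{G_1}$ equals $h^G$ for some convex combination $G$ of $G_0$ and $G_1$.
\end{lemma}

\begin{proof}
The function $\eta^G$ is smooth and periodic. Differentiating it and using \eqref{eq:zeta}, we get
\begin{equation}\label{eq:pq}
p^G=\frac{p_0+(G\circ\zeta)\,p_\mu}{1+\bar G}>0,\qquad
q^G=\frac{q_0+(G\circ\zeta)\,q_\mu}{1+\bar G}.
\end{equation}
For every number $g\ge0$ we have $(h_0+gh_\mu)/(1+g)=h_{\mu\beta(g)}$. Taking $g=\bar G$ gives the speed, and taking $g=G(\zeta(x))$ gives the slope at $x$. Finally, $(1+\bar G)h^G$ and $1+\bar G$ are affine in $G$. So for $G=(1-t)G_0+tG_1$ we have $h^G=(1-t')h^{G_0}+t'h^{G_1}$ with $t'=t(1+\bar G_1)/(1+\bar G)$, and $t'$ runs over $[0,1]$ as $t$ does.
\end{proof}

The speed of $h^G$ depends on the mean of $G$, whereas its slope depends on the values of $\beta\circ G$. Adding mass to $G$ where it is already very large therefore changes the speed and barely changes the slope. This is the mechanism behind the next lemma. A subset of $\T^3$ is {\bf $\eps$-dense} if it meets every open ball of radius $\eps$.

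\begin{lemma}\label{lemma:key}
Given a pencil $(h_\theta)$ and $\eps>0$, there is a pencil $(\hat h_\theta)$ such that
\begin{enumerate}[(a)]
\item $\sigma_0\le\hat\sigma_0\le\hat\sigma_1\le\sigma_1$ and $\hat\sigma_1-\hat\sigma_0\le\eps$;
\item $-\eps<\hat c_0<0$ and $L<\hat c_1<L+\eps$;
\item every curve trapped by $(\hat h_\theta)$ is $\eps$-dense in $\T^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N\ge1$ be an upper bound for $p_\theta$ and $\partial_\theta\sigma_\theta$ on $[0,1]\times\T^3$, and let $\lambda<1$ be the maximum of $|V\sigma_\theta|$ there. We choose the profiles first and the class $k$ afterwards.

\smallskip

{\em The profiles.} Fix $\mu_*\in(0,1)$ with $c_{\mu_*}>L$. As $g$ goes from $0$ to $\infty$, the number $c_{\mu_*\beta(g)}$ increases strictly from $c_0<0$ towards $c_{\mu_*}$. So there are $0<g_0<g_1$ with
$$c_{\mu_*\beta(g_0)}\in(-\eps,0),\qquad c_{\mu_*\beta(g_1)}\in(L,L+\eps).$$
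By Lemmas \ref{lemma:dense} and \ref{lemma:linear}, there is $\gamma>0$ such that the flow of $h_{\mu_*\beta(\gamma)}$ is conjugate to a minimal linear flow. Fix $T>0$ such that all its orbit segments of duration $T$ are $\eps/2$-dense.

Choose two disjoint closed intervals $J_0,J_1\subset\R/\Z$ of positive length, and a profile $G_0$, such that
$$\bar G_0=g_0,\qquad G_0=\gamma\ \text{ on }J_0,\qquad G_0\ge N/\eps\ \text{ on }J_1.$$
This is possible if the intervals are short enough. Let $G_1$ be the sum of $G_0$ and a nonnegative smooth function supported in $J_1$ with integral $g_1-g_0$. Then $\bar G_1=g_1$, $G_1=\gamma$ on $J_0$, and
\begin{equation}\label{eq:close}
0\le\beta\circ G_1-\beta\circ G_0\le\eps/N.
\end{equation}
Indeed, the difference vanishes outside $J_1$, and on $J_1$ it is at most $1/(1+G_0)$. Let $D$ be an upper bound for $|G_0'|$ and $|G_1'|$.

\smallskip

{\em The class.} For every $\mu\in(0,1)$ close enough to $\mu_*$ the following conditions hold, the second one by continuous dependence of a flow on a parameter:
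\begin{enumerate}[(i)]
\item $c_{\mu\beta(g_0)}\in(-\eps,0)$ and $c_{\mu\beta(g_1)}\in(L,L+\eps)$;
\item the orbit segments of duration $T$ of the flow of $h_{\mu\beta(\gamma)}$ are $\eps$-dense.
\end{enumerate}
For every small enough $\delta>0$ we also have
\begin{enumerate}[(i)]
\setcounter{enumi}{2}
\item $\delta N^2D\le(1-\lambda)/2$ and $\delta N^2T\le|J_0|$.
\end{enumerate}
Since $c_0<c_1$, the corresponding points $(-\delta c_\mu,\delta)$ cover a nonempty open subset of $\R^2$. By Lemma \ref{lemma:dense}, there are $\delta$, $\mu$ and an integral class $k$ satisfying (i)--(iii) and \eqref{eq:class}. Using them we define
$$\hat h_0=h^{G_0},\qquad \hat h_1=h^{G_1}.$$

\smallskip

{\em The new pencil.} Lemma \ref{lemma:modulation} and (i) give (b). The same lemma, together with \eqref{eq:close} and $0\le\partial_\theta\sigma_\theta\le N$, gives (a). In particular (P1) and (P2) hold. As for (P3), each $\hat h_\theta$ is a modulation $h^G$ with $|G'|\le D$. By the chain rule and \eqref{eq:zeta},
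$$V\sigma^G=V\sigma_\theta+\partial_\theta\sigma_\theta\cdot\mu\,\beta'(G\circ\zeta)\,(G'\circ\zeta)\,\delta p_\mu,$$
where the partial derivatives of $\sigma_\theta$ are evaluated at $\theta=\theta(x)$. Since $0<\beta'\le1$, condition (iii) gives $|V\sigma^G|\le\lambda+\delta N^2D\le(1+\lambda)/2<1$.

\smallskip

{\em The trapped curves.} Let $x(\tau)$ be trapped by $(\hat h_\theta)$. By \eqref{eq:class},
$$\zeta(x(\tau))=k(x_0)+\delta\big(s(\tau)-c_\mu\tau+\eta_\mu(x(\tau))\big).$$
We have $\hat c_1=c_{\mu\beta(g_1)}<c_\mu$, so \eqref{eq:trapped} shows that $\zeta(x(\tau))\to-\infty$. On the other hand, both $s'$ and $\sigma_\mu$ lie between $\sigma_0$ and $\sigma_1$, and $\sigma_1-\sigma_0\le N$. By \eqref{eq:basic}, the derivative of $\zeta(x(\tau))$ is at most $\delta N^2$ in absolute value. Thus $\zeta(x(\tau))$ crosses some lift of $J_0$ from one end to the other, and it stays in that lift during a time interval of length at least $|J_0|/(\delta N^2)\ge T$. During this interval $\hat\sigma_0=\hat\sigma_1=\sigma_{\mu\beta(\gamma)}$ at $x(\tau)$, so the curve follows an orbit of the flow of $h_{\mu\beta(\gamma)}$. Now (c) follows from (ii).
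\end{proof}

\begin{remark}
Condition (P3) is what will make the limiting vector field uniquely integrable, and to preserve it we needed a class that is small on $P_\ell$ with a nearly prescribed ratio $k(Y)/k(V)$. If $P_\ell$ contained an integer vector $e\neq0$, every class small enough on $P_\ell$ would vanish on $e$, and at most one ratio would be available. The rank of the fundamental group of the stack matters as well, since a group of classes of rank two cannot have dense image in $\R^2$.
\end{remark}

\section{The rotation sets of minimal dynamics}

We are ready for the two main theorems. The first follows by iterating the key lemma, and the second combines it with a change of presentation of the orbit stack.

\medskip

\begin{theorem}[Realization Theorem]\label{thm1}
Let $I$ be a point or a compact segment contained in a totally irrational line $\ell$. Then there is $F\in\HH$ such that $f$ is minimal and $\rho(F)=I$. Moreover, $F(z)-z\in\ell$ for all $z$, so $f$ preserves the linear foliation parallel to $\ell$.
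\end{theorem}

\begin{proof}
Write $\ell=a+\R u$ and $I=a+[0,L]u$. Starting from Example \ref{ex:constant}, apply Lemma \ref{lemma:key} repeatedly with a sequence $\eps_j\to0$, and call $(h^j_\theta)$ the resulting pencils. By (a), the slopes $\sigma^j_0$ increase with $j$, the slopes $\sigma^j_1$ decrease, and both converge uniformly to the same continuous function $\varphi:\T^3\to\R$. By (P3),
$$|\varphi(x+sV)-\varphi(x)|\le|s|\qquad\text{for all }x\in\R^3,\ s\in\R.$$
Hence, for each $x\in\R^3$, the problem
\begin{equation}\label{eq:ode}
s'(\tau)=\varphi(x+\tau Y+s(\tau)V),\qquad s(0)=0,
\end{equation}
has a unique solution $s(\tau,x)$, defined for all $\tau\in\R$. It is continuous in $(\tau,x)$ and periodic in $x$. By uniqueness,
$$\Phi_\tau(x)=x+\tau Y+s(\tau,x)V$$
is a continuous flow on $\R^3$ commuting with $\Z^3$. It moves the first coordinate at unit speed, so the formula $\Phi_1(0,z)=(1,F(z))$ defines an element $F\in\HH$, and
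\begin{equation}\label{eq:iterates}
F^n(z)=z+na+s(n,(0,z))\,u\qquad\text{for all }n\in\Z.
\end{equation}
In particular $F(z)-z\in\ell$.

The forward orbits of $\Phi$ are trapped by all the pencils. By (c) they are dense in $\T^3$. If $Z\subset\T^2$ is nonempty, closed and $f$-invariant, then $\bigcup_{0\le\tau\le1}\Phi_\tau(0\times Z)$ is a closed $\Phi$-invariant subset of $\T^3$ that meets $0\times\T^2$ in $0\times Z$. So $Z=\T^2$, and $f$ is minimal.

By \eqref{eq:trapped} and \eqref{eq:iterates} we have $\rho(F)\subset a+[c^j_0,c^j_1]u$ for every $j$. Then (b) gives $\rho(F)\subset I$.

For the reverse inclusion fix $n\ge1$. Let $s_j(\tau,x)$ be the solution of \eqref{eq:ode} with $\sigma^j_0$ in place of $\varphi$. By \eqref{eq:basic}, $s_j(\tau,x)/\tau\to c^j_0<0$ as $\tau\to\infty$. For each $m\geq1$, the number $s_j(mn,(0,0))$ is a sum of $m$ values of the function $z\mapsto s_j(n,(0,z))$, so this function takes a negative value. Gronwall's inequality gives
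$$|s(n,x)-s_j(n,x)|\le e^n\|\varphi-\sigma^j_0\|_\infty,$$
and letting $j\to\infty$ we conclude that $\min_z s(n,(0,z))\le0$. The same argument, with $\sigma^j_1$ and $c^j_1>L$, shows that $\max_z s(n,(0,z))\ge nL$. Given $c\in[0,L]$, the intermediate value theorem provides a point $z_n$ with $s(n,(0,z_n))=nc$. Then $(F^n(z_n)-z_n)/n=a+cu$. As $n$ is arbitrary, $a+cu\in\rho(F)$.
\end{proof}

In view of Example \ref{ex:typical}, the segments that violate the Franks--Misiurewicz conjecture are the typical ones.

\begin{corollary}\label{cor:typical}
Almost every segment, and also a generic segment, has irrational slope, contains no rational point, and is the rotation set of a minimal homeomorphism.
\end{corollary}

\begin{theorem}[Classification Theorem]\label{thm2}
A set $I\subset\R^2$ equals $\rho(F)$ for some $F\in\HH$ with $f$ minimal if and only if it is a nonempty compact convex subset of a totally irrational line.
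\end{theorem}

\begin{proof}
Sufficiency is Theorem \ref{thm1}. Conversely, let $f$ be minimal. It has no periodic points, so by (R1) and (R3) the set $I=\rho(F)$ is either a point outside $\Q^2$ or a nondegenerate segment. The first case is settled by Example \ref{ex:lines}. In the second, let $\ell$ be the line through $I$. By (R5), it has irrational slope and $I\cap\Q^2=\emptyset$.

Suppose that $\ell$ contains a rational point $r$, and let $\ell'$ be the vertical line through $r$. It is disjoint from $I$, because $\ell\cap\ell'=\{r\}$. The group $P_{\ell'}\cap\Z^3$ is a direct summand of rank two, so $\Z^3$ has a basis $e_1,e_2,e_3$ such that $e_2,e_3$ span $P_{\ell'}$ and $e_3$ is a multiple of $(1,r)$. Let $A\in GL_3(\Z)$ send this basis to the standard one. Its first row has kernel $P_{\ell'}$, which misses $\{1\}\times I$. Proposition \ref{prop:change} then gives $F'\in\HH$ with $f'$ minimal and $C(F')=A\,C(F)$. This cone spans the plane $AP_\ell$, which contains $Ae_3=(0,0,1)$. So $\rho(F')$ is a nondegenerate vertical segment, contradicting (R5).
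\end{proof}

\begin{remark}
Without minimality, segments $I\subset\ell$ can be sorted by the rank of $P_\ell\cap\Z^3$. Theorem \ref{thm1} settles rank zero. The segments of rank two, and those of rank one with a rational endpoint, are the ones allowed in \cite{fm}. Those of rank one with a rational interior point are excluded by (R4). Every other segment either has rational slope and no rational points, or is turned into such a segment by the matrix $A$ of the last proof. That case of the conjecture, for maps that are not minimal, is outside the scope of this paper.
\end{remark}

\section{Applications and examples}

We finish by examining how regular the homeomorphisms of Theorem \ref{thm1} can be, and by restating the construction in terms of differential equations.

\subsection*{Diophantine segments}

A vector $w\in\R^2$ is {\bf Diophantine} if there are $b,\kappa>0$ such that ${\rm dist}(m\cdot w,\Z)\ge b|m|^{-\kappa}$ for all nonzero $m\in\Z^2$. Almost every vector is Diophantine. For such a $w$, the Erd\H os--Tur\'an--Koksma inequality \cite[Ch. 2]{kn} bounds the discrepancy of its first $n$ multiples by a constant times $1/Q+Q^{\kappa+2}/n$, for every integer $Q\ge1$. Consequently there is $\kappa'>0$ such that
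\begin{equation}\label{eq:dioph}
\{jw:0\le j\le R^{\kappa'}\}\ \text{ is $1/R$-dense in $\T^2$ for all }R\ge2.
\end{equation}
We call $F\in\HH$ {\bf bi-H\"older} if $f$ and $f^{-1}$ are H\"older continuous with some positive exponent.

\begin{proposition}\label{prop:holder}
Let $I$ be a compact segment of the line $\{z:\omega\cdot z=1\}$. If $\omega$ and some point of $I$ are Diophantine, then the map $F$ of Theorem \ref{thm1} can be chosen bi-H\"older. This applies to almost every segment.
\end{proposition}

\begin{proof}
The last claim holds because $(a,b)\mapsto\omega$ is a submersion on the set of linearly independent pairs. For the first one, write $I=a+[0,L]u$, and let $w=a+c_*u\in I$ be Diophantine. Say that a pencil has {\em size at most $M$}, where $M\ge2$, if $M$ bounds
$$\|\eta_i\|_{C^2},\quad \|1/p_i\|_\infty,\quad |c_i|\quad(i=0,1),\qquad
\frac1{|c_0|},\quad\frac1{c_1-L},\quad\frac1{1-\lambda},$$
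with $\lambda=\max|V\sigma_\theta|$ as before. Call a quantity {\em polynomial} if it is at most $M^C$, with $C$ depending only on $a,u,L,c_*$. For instance, the constant $N$ in Lemma \ref{lemma:key} and the Lipschitz constants of the slopes on $\T^3$ can be taken polynomial. We claim that, for $\eps=1/M$, the choices in the proof of that lemma can be made so that the new pencil has polynomial size.

Take $c_{\mu_*}=(L+c_1)/2$. The equation $c_{\mu_*\beta(g)}=c$ has the solution $g=(c-c_0)/(c_{\mu_*}-c)$. Let $g_0,g_1,\gamma$ be the solutions for $c=-1/(4M)$, $c=L+1/(4M)$ and $c=c_*$. In each case the numerator and the denominator lie in $[1/(4M),2M]$, so these numbers and their inverses are polynomial. If we build $G_0$ and $G_1$ from rescaled copies of a fixed bump function, then $1/|J_0|$ and their $C^1$ norms are polynomial.

The conjugacies of Lemma \ref{lemma:linear} and their inverses have polynomial Lipschitz constants. By \eqref{eq:dioph} for $w$, we can therefore take $T$ polynomial. During time $T$, the linear flows of $Y+cV$ and $Y+c_*V$ stay within $T|c-c_*||V|$ of each other. It follows that there is a polynomial $R$ such that, whenever
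$$|\mu-\mu_*|<1/R,\qquad 1/(2R)<\delta<1/R,$$
we have $\mu\in(0,1)$, conditions (i)--(iii) hold, and the two speeds in (i) are within $1/(8M)$ of their values at $\mu_*$. For $R$ large, the corresponding points $(-\delta c_\mu,\delta)$ lie in the unit disc, and they cover a disc whose inverse radius is polynomial.

Let $E$ be the invertible matrix with rows $a$ and $u$. Since $E\omega=(1,0)$, every integral class $k=(k_0,k')\in\Z\times\Z^2$ satisfies
$$(k(Y),k(V))=E(k'+k_0\omega).$$
By \eqref{eq:dioph} for $\omega$, we can solve \eqref{eq:class} with $\delta,\mu$ in the above range and $|k|$ polynomial. Formulas \eqref{eq:modulation} and \eqref{eq:pq} now show that $\|\hat\eta_i\|_{C^2}$ and $\|1/\hat p_i\|_\infty$ are polynomial. Also $|\hat c_0|$ and $\hat c_1-L$ are at least $1/(8M)$, and $1-\hat\lambda\ge1/(2M)$. This proves the claim.

We can thus run the proof of Theorem \ref{thm1} with pencils $(h^j_\theta)$ of size at most $M_j$, where $M_{j+1}=M_j^C$ for a fixed $C>1$. Then $\|\varphi-\sigma_0^{j+1}\|_\infty\le1/M_j$, and $\sigma_0^{j+1}$ is $M_j^{C'}$-Lipschitz for a fixed $C'$. Given points $x,x'$ at a small distance $d>0$, let $j$ be the largest index with $M_j^{C'+1}\le1/d$. We obtain
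$$|\varphi(x)-\varphi(x')|\le 2/M_j+M_j^{C'}d\le3/M_j\le3\,d^{1/(C(C'+1))}.$$
So $\varphi$ is H\"older continuous. By Gronwall's inequality applied to \eqref{eq:ode},
$$|s(\pm1,x)-s(\pm1,x')|\le e\,\sup_y|\varphi(y+x)-\varphi(y+x')|,$$
and \eqref{eq:iterates} shows that $F$ is bi-H\"older.
\end{proof}

\begin{example}
The segment from $(1/\sqrt2,0)$ to $(0,1/\sqrt3)$ is the rotation set of a bi-H\"older minimal homeomorphism. Indeed, both $\omega=(\sqrt2,\sqrt3)$ and the midpoint of the segment have algebraic coordinates which, together with $1$, are linearly independent over $\Q$. Such vectors are Diophantine by Liouville's inequality.
\end{example}

\subsection*{Rotation sets that no diffeomorphism has}

Some arithmetic hypothesis is needed in Proposition \ref{prop:holder}. The reason is that the segments excluded by Le Calvez and Tal are dense.

\begin{proposition}\label{prop:generic}
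A generic segment is the rotation set of a minimal homeomorphism, but not of any bi-H\"older element of $\HH$. In particular, it is not the rotation set of any $C^1$ diffeomorphism, minimal or not.
\end{proposition}

\begin{proof}
For $m\ge1$, let $\HH_m$ consist of the maps $F\in\HH$ with $|F(z)-z|\le m$ for all $z$ and
$$|F^{\pm1}(z)-F^{\pm1}(z')|\le m|z-z'|^{1/m}\qquad\text{whenever }|z-z'|\le1.$$
These sets are compact by the Arzel\`a--Ascoli theorem, and every bi-H\"older map belongs to one of them. Let $\Sigma_m\subset\R^4$ be the set of pairs $(a,b)$ such that $[a,b]=\rho(F)$ for some $F\in\HH_m$. By Corollary \ref{cor:typical}, it suffices to show that $\Sigma_m$ is nowhere dense.

The nondegenerate segments with irrational slope and rational midpoint are dense. Suppose that one of them, $[a,b]$, is a limit of segments $\rho(F_j)$ with $F_j\in\HH_m$. Passing to a subsequence, $F_j\to F\in\HH_m$. By the first part of (R2), $\rho(F)\supset[a,b]$, and by the second part, $\rho(F)$ has empty interior. So $\rho(F)$ is a segment of irrational slope with a rational point in its relative interior, contradicting (R4). Hence the closure of $\Sigma_m$ misses a dense set.
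\end{proof}

\subsection*{Quasi-periodic differential equations}

Consider a scalar equation $s'=\psi(\tau,s)$, with $\psi$ continuous and Lipschitz in $s$. If $\psi$ is periodic in both variables, then by Poincar\'e's theory $s(\tau)/\tau$ converges for every solution. Call $\psi$ {\bf quasi-periodic} if it is the composition of an affine map $\R^2\to\T^d$ with a continuous function on $\T^d$. Convergence can already fail for $d=3$.

\begin{proposition}
There is a quasi-periodic function $\psi$, $1$-Lipschitz in $s$, such that some solution of $s'=\psi(\tau,s)$ satisfies
$$\liminf_{\tau\to\infty}s(\tau)/\tau=0,\qquad\limsup_{\tau\to\infty}s(\tau)/\tau=1.$$
\end{proposition}

\begin{proof}
Take $L=1$ in the proof of Theorem \ref{thm1}. By (R1) and \eqref{eq:iterates}, there is a point $z$ with $s(n,(0,z))/n\to0$. The same holds at every point of its orbit under the lifted action, and this orbit is dense. So for each $m\ge1$ the open set
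$$\{z\in\R^2: s(n,(0,z))/n<1/m\ \text{ for some }n\ge m\}$$
is dense. Using the other endpoint of $I$, so is the open set defined by the condition $s(n,(0,z))/n>1-1/m$. By Baire's theorem some $z$ belongs to all these sets. Equation \eqref{eq:ode} with $x=(0,z)$ then has a solution with $\liminf s(\tau)/\tau\le0$ and $\limsup s(\tau)/\tau\ge1$. The opposite inequalities follow from \eqref{eq:trapped}.
\end{proof}

Propositions \ref{prop:holder} and \ref{prop:generic} show that, once some regularity is imposed, the realization of a segment depends on finer arithmetic than total irrationality. We do not know whether the rotation segments of smooth diffeomorphisms form a set of positive measure.

\begin{thebibliography}{99}

\bibitem{ak} D. V. Anosov and A. B. Katok, {\em New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970), 1--35.

\bibitem{bcj} F. B\'eguin, S. Crovisier and T. J\"ager, {\em A dynamical decomposition of the torus into pseudo-circles}, Contemp. Math. 692 (2017), 39--50.

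\bibitem{chp} A. Cabrera, M. del Hoyo and E. Pujals, {\em Discrete dynamics and differentiable stacks}, arXiv preprint (2018); Rev. Mat. Iberoam. 36 (2020).

\bibitem{f1} J. Franks, {\em Recurrence and fixed points of surface homeomorphisms}, Ergodic Theory Dynam. Systems 8$^*$ (1988), 99--107.

\bibitem{f2} J. Franks, {\em Realizing rotation vectors for torus homeomorphisms}, Trans. Amer. Math. Soc. 311 (1989), 107--115.

\bibitem{fm} J. Franks and M. Misiurewicz, {\em Rotation sets of toral flows}, Proc. Amer. Math. Soc. 109 (1990), 243--249.

\bibitem{jt} T. J\"ager and F. A. Tal, {\em Irrational rotation factors for conservative torus homeomorphisms}, Ergodic Theory Dynam. Systems 37 (2017).

\bibitem{ko} A. Kocsard, {\em On the dynamics of minimal homeomorphisms of $\T^2$ which are not pseudo-rotations}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021); arXiv:1611.03784.

\bibitem{kps} A. Koropecki, A. Passeggi and M. Sambarino, {\em The Franks--Misiurewicz conjecture for extensions of irrational rotations}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021); arXiv:1611.05498.

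\bibitem{kn} L. Kuipers and H. Niederreiter, {\em Uniform distribution of sequences}, Wiley, 1974.

\bibitem{kw} J. Kwapisz, {\em A priori degeneracy of one-dimensional rotation sets for periodic point free torus maps}, Trans. Amer. Math. Soc. 354 (2002), 2865--2895.

\bibitem{lt} P. Le Calvez and F. A. Tal, {\em Forcing theory for transverse trajectories of surface homeomorphisms}, Invent. Math. 212 (2018), 619--729.

\bibitem{mz} M. Misiurewicz and K. Ziemian, {\em Rotation sets for maps of tori}, J. London Math. Soc. 40 (1989), 490--506.

\bibitem{mz2} M. Misiurewicz and K. Ziemian, {\em Rotation sets and ergodic measures for torus homeomorphisms}, Fund. Math. 137 (1991), 45--52.

\bibitem{ps} A. Passeggi and M. Sambarino, {\em Deviations in the Franks--Misiurewicz conjecture}, Ergodic Theory Dynam. Systems 40 (2020); arXiv:1803.03294.

\end{thebibliography}

\end{document}
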